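# The strong Onsager theorem in Hölder spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct weak solutions of the three-dimensional Euler equations which are Hölder continuous with every exponent $\beta<1/3$, satisfy the local energy inequality, and lose kinetic energy. More precisely, every space-time distribution of regularity $0-$, and in particular every bounded function, is the Duchon–Robert dissipation of such a solution. This proves the strong Onsager conjecture in Hölder spaces below the endpoint. It strengthens the $L^3$-based theorem of Giri, Kwon and Novack, and it raises the Hölder exponent of De Lellis and Kwon from $1/7-$ to $1/3-$.

## 1. Introduction

This paper concerns weak solutions of the incompressible Euler equations
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0 \tag{1.1}$$
on $\mathbb T^3\times[0,T]$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. The *Duchon–Robert dissipation* of a solution $u\in L^3_{t,x}$ is the distribution $D[u]$ defined by
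$$\partial_t\tfrac12|u|^2+\operatorname{div}\big((\tfrac12|u|^2+p)u\big)=-D[u]. \tag{1.2}$$
It vanishes if $u\in L^3_tB^\beta_{3,\infty}$ for some $\beta>1/3$ [DR]. The *local energy inequality* is the condition $D[u]\ge0$.

**Strong Onsager conjecture in Hölder spaces.** *For every $\beta<1/3$ there is a weak solution $u\in L^\infty_tC^\beta_x$ with $D[u]\ge0$ and $D[u]\ne0$.*

De Lellis and Kwon [DK] proved this for $\beta<1/7$. Giri, Kwon and Novack [GKN] reached every $\beta<1/3$ in the larger space $C^0_t(B^\beta_{3,\infty}\cap L^{1/(1-3\beta)})$. We prove the conjecture with one solution for all $\beta<1/3$, and we prescribe the dissipation. Write $C^{\alpha-}=\bigcap_{\beta<\alpha}C^\beta$.

**Theorem 1.1 (Prescribed local dissipation).** *Let $T>0$ and $E=\operatorname{div}_{t,x}G$, where $G\in C^{1-}(\mathbb T^3\times[0,T];\mathbb R^4)$. Then (1.1) has a weak solution*
$$u\in C^{1/3-}(\mathbb T^3\times[0,T])\qquad\text{with}\qquad D[u]=E.$$

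Every bounded $E$ has this form, as one sees by solving a Poisson equation in space-time. For $E=1$ the local energy inequality is strict everywhere and the total energy decreases linearly. Since $C^{1/3-}_{t,x}\subset C^0_t(B^\beta_{r,\infty}\cap L^\infty)$ for all $\beta<1/3$ and $1\le r\le\infty$, Theorem 1.1 contains the main theorem of [GKN].

**Theorem 1.2 (Non-uniqueness).** *Let $v$ be a smooth solution of (1.1) on $[0,T]$, let $0<T_0<T$, and let $\delta>0$. There are uncountably many weak solutions $u\in C^{1/3-}$ with $D[u]\ge0$ and $\|u-v\|_\infty<\delta$ which coincide on $[0,T_0]$ and have distinct energies at time $T$.*

Away from $t=0,T$, the class of dissipations in Theorem 1.1 is the largest possible. Indeed, by [DDII, Theorem 1.1], $u\in L^\infty_tC^\beta_x$ implies $D[u]\in B^{2\beta/(1-\beta)-1}_{\infty,\infty}$ locally in space-time. For this class the conclusion cannot be improved to $u\in L^\infty_tC^{1/3}_x$, which forces $D[u]$ to be bounded by the formula of [DR].

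Isett's original statement of the conjecture [Is2] asks for a dissipative solution in $L^\infty_tC_x^{1/3}$ itself. **That endpoint is not settled here.** To our knowledge it is open even without the local energy inequality.

### 1.1. Mathematical and physical background

Strong $L^3$ limits of suitable Navier–Stokes solutions with vanishing viscosity satisfy $D[u]\ge0$ [DR]. This is the reason for imposing the inequality on models of turbulence.

For the total energy, conservation above the exponent $1/3$ was proved in [CET]. The convex integration program of De Lellis and Székelyhidi [DS2, BDIS] led to Isett's non-conservative solutions below $1/3$ [Is1]. Solutions with decreasing energy were constructed in [BDSV], and non-conservative solutions in $C^{1/3-}$ in [Is3]. These results do not give the sign of $D[u]$.

Bounded solutions with a strict local energy inequality appear in [DS1]. Isett [Is2] obtained the first continuous ones, with exponent $1/15-$. He introduced the relaxed energy balance, and the cancellation of its current by cubic interactions, which are used in [DK], in [GKN] and here.

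A heuristic computation in [GKN, §1.2] indicates that Nash iterations in Hölder spaces stop at the exponent $1/4$. That paper avoids the obstruction through intermittency, following [NV]. We avoid it through an exact cancellation.

### 1.2. Blueprint for a scheme without cutoffs

This subsection is informal. Choose units in which a velocity increment has amplitude $1$ and frequency $M\gg1$, while the old velocity gradient is at most $1$. The new stress $R'$ then has size $M^{-1}$. The next amplitude is $M^{-1/2}$, and the new velocity $u'$ varies by that amount over distances $M^{-3/2}$. This is the scaling $1/3$.

The next increment can cancel an energy current of size $M^{-3/2}$. However, the work $R':\nabla u'$ is in general of size $1$ at frequency $M$, which requires a current of size $M^{-1}$. This mismatch produces the exponent $1/4$. We arrange that
$$R':\nabla u'=O(M^{-1/2})\quad\text{pointwise}.$$

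**Parallel shear flows.** At each time, the increment is to leading order a single parallel flow $b\,H(M\theta)$, with transported phases $\theta$ and $b\cdot\nabla\theta=0$. Changing $b$ requires the force $aH$, where $a=D_tb+(\nabla u)b$. The work of the corresponding stress is proportional to $a\cdot b$. The direction of $b$ may therefore turn freely, provided that $|b|^2/2$ obeys the averaged energy balance.

**Rearrangement.** Phases must be replaced regularly, and switching a wave off would do work. We pass instead from one phase to the next through area-preserving rearrangements of $H$, realized by a stress that does no work. The level sets of $H$ reconnect in this process, and we design $H$ to remain almost $C^2$. The underlying flow is a variant of the isochronous cellular flows in [YZ, EZ].

**Moments.** The tensor $b\otimes b$ has rank one, so it can match the old stress only on average in time. As in the scheme of Giri and Radu [GR] (see also [CL]), the difference is absorbed by the linearized Euler equations. We steer $b$ so that many time moments match. The velocity and the unresolved energy then return to their old values at the end of each short time interval.

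The comparison with exact Euler solutions and the use of a vector potential come from [Is1, BDSV]. Absorbing errors by a finite iteration goes back to Källén [Kä].

### 1.3. Organization

Section 2 states the inductive proposition and deduces both theorems. Section 3 constructs the profile and the steering. Section 4 replaces the stress by one of rank one, and Section 5 adds the increment and estimates the errors. The appendix treats the linearized Euler equations.

## 2. Inductive proposition and proof of the main theorems

### 2.1. Relaxed equations

We write $(\nabla u)_{ij}=\partial_ju_i$, $(\operatorname{div}R)_i=\partial_jR_{ij}$ and $D_u=\partial_t+u\cdot\nabla$. The trace-free part of a matrix $F$ is $F^\circ$.

**Definition 2.1.** A *relaxed flow* with dissipation $E\in L^\infty$ is a distributional solution $(u,p,R,k,\varphi)$ of
$$D_uu+\nabla p+\operatorname{div}R=0,\qquad D_uk+R:\nabla u+\operatorname{div}\varphi=-E. \tag{2.1}$$
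Here $u$ is divergence-free with zero mean, $u$ and the scalar $k$ are Lipschitz in $(x,t)$, $R$ is symmetric, and $p,\nabla p,R,\varphi$ are bounded.

No sign is imposed on $R$ or $k$. Given the first equation in (2.1), the second is equivalent to
$$\partial_t(\tfrac12|u|^2+k)+\operatorname{div}\big((\tfrac12|u|^2+k+p)u+Ru+\varphi\big)=-E. \tag{2.2}$$

### 2.2. Parameters and inductive assumption

For $0<\epsilon\le1/100$ and $0<\ell<1$, set
$$\eta=\ell^\epsilon,\qquad \kappa=\eta^\epsilon,\qquad \gamma=1-\epsilon.$$
To express a flow *in the units $(\ell,V)$*, we divide $x$ by $\ell$, $t$ by $\ell/V$, $u$ by $V$, $(p,R,k)$ by $V^2$, $\varphi$ by $V^3$, and $E$ by $V^3/\ell$. The result is a relaxed flow on $\ell^{-1}\mathbb T^3\times[0,TV/\ell]$.

A flow satisfies $\mathrm H(\ell,V,\epsilon)$ if, in these units, $\mathcal D=(\nabla u,\nabla p,R,k,\varphi)$ obeys
$$\|\mathcal D\|_\infty\le\kappa,\qquad \sup_{|\xi|\le1}\|\mathcal D(\cdot+\xi,\cdot)-\mathcal D\|_\infty\le\eta. \tag{2.3}$$
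No bound on time derivatives is propagated. We also put $\|f\|_*=\|f\|_\infty+\eta^{2\gamma}[f]_\gamma$, where $[f]_\gamma$ is the spatial Hölder seminorm, taken uniformly in time.

### 2.3. Inductive proposition and proofs of Theorems 1.1 and 1.2

**Proposition 2.2 (Inductive proposition).** *For each $\epsilon$ there is $\ell_*(\epsilon)>0$ with the following property. Let $\ell\le\ell_*(\epsilon)$ and $\ell\le TV\le\ell^{-1}$. Suppose that a relaxed flow satisfies $\mathrm H(\ell,V,\epsilon)$ and $\ell V^{-3}\|E\|_\infty\le\eta^3$. Then there is a relaxed flow $(u',p',R',k',\varphi')$ with the same dissipation such that, in the units $(\ell,V)$,*
$$\|u'-u\|_\infty\le\kappa^{-1},\qquad \eta^2\|\nabla u'\|_*+\|\nabla p'\|_*+\eta^{-2}\|R'\|_*+\eta^{-3}\|(k',\varphi')\|_*\le\kappa^{-2}. \tag{2.4}$$
*In these units, the new flow up to time $t$ depends only on the old flow up to time $t+\kappa$.*

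**Proof of Theorem 1.1.** *Step 1: Parameters.* We decrease $\ell_*(\epsilon)$ as needed, depending on $G$ and $T$. Let $\epsilon_0=1/100$, $\ell_0\le\ell_*(\epsilon_0)$ and $V_0=\eta_0^{-1}$. Define
$$\ell_{q+1}=\eta_q^3\ell_q,\qquad V_{q+1}=\eta_q^{1-9\epsilon_q}V_q.$$
Put $\epsilon_{q+1}=\epsilon_q/2$ if $\ell_{q+1}\le\ell_*(\epsilon_q/2)$, and $\epsilon_{q+1}=\epsilon_q$ otherwise. Then $\ell_q\le\ell_*(\epsilon_q)$, $\ell_{q+1}\le\ell_q/2$ and $\epsilon_q\to0$. Since $V_{q+1}/V_q=(\ell_{q+1}/\ell_q)^{1/3-3\epsilon_q}$, we have
$$\ell_q^{1/3-3\epsilon_q}\le V_q\le V_0,\qquad V_q=\ell_q^{1/3-o(1)}. \tag{2.5}$$
In particular $\ell_q\le TV_q\le\ell_q^{-1}$.

Extend $G$ constantly in time outside $[0,T]$. Let $G_q$ be its space-time mollification at scale $\ell_q^5$, and put $E_q=\operatorname{div}_{t,x}G_q$. Using $G\in C^{1-\epsilon_q}$ and $G\in C^{4/5}$, we get
$$\|E_q\|_\infty\le C(\epsilon_q)\eta_q^{-5}\le\eta_q^{-6},\qquad \|G_{q+1}-G_q\|_\infty\le C\ell_q^4.$$
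By (2.5), $\ell_qV_q^{-3}\|E_q\|_\infty\le\eta_q^3$.

*Step 2: Iteration.* We construct relaxed flows with dissipation $E_q$ which satisfy $\mathrm H(\ell_q,V_q,\epsilon_q)$. For $q=0$, take $u,p,R$ equal to zero and $(k,\varphi)=-G_0$. Then $\|\mathcal D\|_\infty\le C\eta_0^2$, so (2.3) holds.

Given the $q$-th flow, apply Proposition 2.2, and write $\eta,\kappa$ for $\eta_q,\kappa_q$. Passing to the units $(\ell_{q+1},V_{q+1})$ multiplies $\nabla u'$, $\nabla p'$, $(R',k')$ and $\varphi'$ respectively by
$$\eta^2\kappa^9,\qquad \eta\kappa^{18},\qquad \eta^{-2}\kappa^{18},\qquad \eta^{-3}\kappa^{27}.$$
By (2.4), the new $\mathcal D$ is bounded by $C\kappa^7$. The new unit length is $\eta^3$ in the old units, so the oscillation in (2.3) is at most $C\kappa^7\eta^\gamma=C\kappa^6\eta$. Since $\kappa_{q+1}\ge\kappa^2$ and $\eta_{q+1}\ge\kappa^3\eta$, both bounds in (2.3) hold with an extra factor $1/2$.

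Now write $G_{q+1}-G_q=(g_0,g)$, and replace $(k',\varphi')$ by $(k'-g_0,\ \varphi'-g+g_0u')$. This changes the dissipation to $E_{q+1}$. In the new units $|u'|\le C/\ell_{q+1}$, since $u'$ has zero mean. Also $V_{q+1}^2,V_{q+1}^3\ge\ell_{q+1}$. Hence $\mathcal D$ changes by at most $C\ell_q^4\ell_{q+1}^{-2}\le\eta_{q+1}/4$, which closes the induction.

*Step 3: The limit.* By (2.4), (2.5) and interpolation,
$$\|u_{q+1}-u_q\|_{C^0_tC^\beta_x}\le\ell_q^{1/3-\beta-o(1)}.$$
Thus $u_q\to u$ in $C^0_tC^\beta_x$ for all $\beta<1/3$. The fields $R_q,k_q,\varphi_q$ tend to zero uniformly. The zero-mean pressures $-\Delta^{-1}\operatorname{div}\operatorname{div}(u_q\otimes u_q+R_q)$ converge in $L^\infty_tL^2_x$. Passing to the limit in the momentum equation and in (2.2) gives (1.1) and $D[u]=E$.

Let $u^r$ be the spatial mollification of $u$ at scale $r$. Then $\|u-u^r\|_\infty\le Cr^\beta$, while (1.1) and Schauder estimates give $\|\partial_tu^r\|_\infty\le Cr^{\beta-1}$. Taking $r=|t-t'|$ shows that $u$ is $C^\beta$ in time. ∎

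**Proof of Theorem 1.2.** After a Galilean transformation, $v$ has zero mean. Let $p_v$ be its pressure and fix $T_1\in(T_0,T)$. Use the parameters above with $V_0=\ell_0^{1/3-3\epsilon_0}$. For $0<\lambda\le\ell_0$, start from
$$(v,\ p_v,\ 0,\ -\lambda(t-T_1)_+,\ 0),$$
and keep $E=\lambda\mathbf 1_{t>T_1}$ at every stage. Initially $\|\mathcal D\|_\infty\le C\ell_0^{1/3}$, so the iteration applies.

Now $\ell_q^{1/3}\le V_q\le\ell_q^{1/3-3\epsilon_0}$. For small $\ell_0$ we therefore have $\sum_qV_q/\kappa_q<\delta$ and $\sum_q\kappa_q\ell_q/V_q<T_1-T_0$. The first inequality gives $\|u-v\|_\infty<\delta$. The second shows that $u|_{[0,T_0]}$ is independent of $\lambda$. The energy lost by time $T$ is $(2\pi)^3\lambda(T-T_1)$. ∎

## 3. Convex integration set-up and preliminary results

The two objects constructed here do not depend on $\ell$. Brackets $\langle\cdot\rangle$ denote averages in the periodic variable $y$.

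### 3.1. Rearranging a shear profile

**Lemma 3.1 (Profile).** *Let $0<\gamma<1$. There is an even function $h\in C^\infty(\mathbb T)$ with*
$$\langle h\rangle=0,\qquad\langle h^2\rangle=1,\qquad m:=\tfrac12\langle h^3\rangle\ne0,$$
*and there are $H:[0,1]\times\mathbb T^2\to\mathbb R$ and $\sigma:[0,1]\times\mathbb T^2\to\mathbb R^2$ such that:*

1. *$H$ and $\partial_sH$ are bounded in $C^{1,\gamma}(\mathbb T^2)$, and $\sigma$ is Lipschitz;*
2. *$H(0,y)=h(y_1)$, $H(1,y)=h(y_2)$, and every $H(s,\cdot)$ has the distribution of $h$;*
3. *$H$ is even and $\sigma$ is odd under $y\mapsto-y$;*
4. *$\partial_sH=\operatorname{div}_y\sigma$ and $\sigma\cdot\nabla_yH=0$.*

**Proof.** We construct an incompressible flow which turns the square $Q=[0,\pi]^2$ through a right angle. Let $o$ be the center of $Q$, and let $\varrho(y)=(\pi-y_2,y_1)$ be the quarter turn about $o$.

*Step 1: The corner.* In polar coordinates $(r,\omega)$ about the origin, define $\phi(\omega)$ by $\phi+\frac\gamma2\sin2\phi=2\omega$. This function is smooth, odd and increasing, and $\phi(\omega+\pi/2)=\phi(\omega)+\pi$. Set
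$$\Theta=r^{1+\gamma}\cos\phi,\qquad \psi=\tfrac12r^{1-\gamma}\sin\phi.$$
Then $d\Theta\wedge d\psi=\frac12r(1+\gamma\cos2\phi)\phi'\,dr\wedge d\omega=r\,dr\wedge d\omega$, that is,
$$\partial_1\Theta\,\partial_2\psi-\partial_2\Theta\,\partial_1\psi=1. \tag{3.1}$$
In each variable $\Theta$ is even and $\psi$ is odd. Exchanging the variables reverses the sign of $\Theta$ and preserves $\psi$. By homogeneity, $\Theta\in C^{1,\gamma}$ and $\psi\nabla\Theta$ is Lipschitz.

*Step 2: A collar of $\partial Q$.* Keep these formulas near the origin. Continue $\Theta$ smoothly to a neighborhood of the segment $(0,\pi/2]\times\{0\}$ so that it is even in $y_2$, satisfies $\partial_1\Theta>0$ on the segment, and equals $\frac12+y_1-\frac\pi2$ near $(\pi/2,0)$.

Continue $\psi$ by solving the linear equation (3.1) with $\psi=0$ on the segment. This Cauchy problem is noncharacteristic. By uniqueness, its solution is odd in $y_2$, agrees with the formula of Step 1 near the corner, and equals $y_2$ near $(\pi/2,0)$.

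Extend both functions to the segment $\{0\}\times(0,\pi/2]$ and its neighborhood by the exchange symmetry. Then extend them around $\partial Q$ by
$$\psi\circ\varrho=\psi,\qquad\Theta\circ\varrho=\Theta+1,$$
with $\Theta$ taking values in $\mathbb R/4\mathbb Z$. The explicit formulas show that these definitions agree near the midpoints of the edges.

*Step 3: An isochronous flow.* On the open edges, $(o-y)\cdot\nabla\psi>0$. The same holds inside $Q$ near the origin. Indeed, there $\partial_r\psi>0$ and $(o-y)\cdot e_r>0$, while $\partial_\omega\psi$ and $(o-y)\cdot e_\omega$ both have the sign of $\pi/4-\omega$.

Hence, for small $\lambda>0$, the level sets $\{\psi=\lambda\}$ are smooth $\varrho$-invariant radial graphs about $o$, whose radii have negative $\lambda$-derivative. Extend this family to $0<\lambda<1$, preserving these properties and ending with the circles of radius $\sqrt{1-\lambda}$. This extends $\psi$ smoothly to the interior of $Q$.

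The period $P(\lambda)$ of the field $v=(\partial_2\psi,-\partial_1\psi)$ on $\{\psi=\lambda\}$ is smooth and positive, and it is constant near $\lambda=1$. It equals $4$ for small $\lambda$, since $v\cdot\nabla\Theta=1$ by (3.1). Replace $\psi$ by $\frac14\int_0^\psi P$. This changes nothing near $\partial Q$ and makes every period equal to $4$.

Let $\Xi_s$ be the resulting flow. The map $\varrho$ commutes with it and preserves its orbits, so $\varrho$ acts on each orbit as a time shift. The shift is an integer because $\varrho^4=\mathrm{id}$. It depends continuously on the orbit and equals $1$ near $\partial Q$. Therefore $\Xi_1=\varrho$.

*Step 4: The profile.* Choose $h$ with the required moments and with support very close to $\pm\pi/2$. In a thin collar of $\partial Q$ we then have $h(y_1)=g(\Theta)$ for a smooth $g$, because $\Theta$ is injective on $\partial Q$ and affine in $y_1$ near the midpoints of the horizontal edges.

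Set $H(s,y)=h\big((\Xi_{-s}y)_1\big)$. In the collar $H=g(\Theta-s)$. Extend $H$ evenly and $\psi$ oddly in each variable to $\mathbb T^2$, and put
$$\sigma=\psi\,(\partial_2H,-\partial_1H).$$
Both $H$ and $\sigma$ are smooth away from the corners, and Step 1 gives (1) at the corners. Property (2) holds because $\Xi_s$ preserves area and $(\varrho^{-1}y)_1=y_2$. Property (3) follows from the reflections. Finally, $\operatorname{div}\sigma=-v\cdot\nabla H=\partial_sH$ and $\sigma\cdot\nabla H=0$. ∎

### 3.2. Steering the direction

Index the basis vectors and coordinates of $\mathbb R^3$ modulo $3$. For an integer $A\ge1$, let $\mathbb V=(\mathrm{Sym}_0)^A\times\mathbb R^3$, where $\mathrm{Sym}_0$ is the space of trace-free symmetric matrices. Given $N$, divide $[0,1]$ into the intervals
$$J_i=\Big[\frac{i-1}N,\frac{i-1/8}N\Big],\qquad J_i'=\Big[\frac{i-1/8}N,\frac iN\Big],\qquad1\le i\le N.$$
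For $\mathbf n=(n_0,\dots,n_{N+1})$ near $\mathbf e=(e_0,\dots,e_{N+1})$, put $\nu_i=n_i\times n_{i+1}/|n_i\times n_{i+1}|$.

**Lemma 3.2 (Steering).** *Given $A$ and $m\ne0$, there are a multiple $N$ of $3$ and a unit vector $B(s,c,\mathbf n)$, defined for $s\in[0,1]$ and $(c,\mathbf n)$ near $(0,\mathbf e)$ with $c\in\mathbb V$, with the following properties. It is smooth in $(c,\mathbf n)$, and it is Lipschitz in $s$ together with these derivatives. Moreover:*

1. *$B\perp n_i$ on $J_i$, $B=\nu_i$ on $J_i'$, and $B=\nu_0$ at $s=0$;*
2. *for $\mathbf n=\mathbf e$,*
$$\bigg(\Big(\int_0^1s^j(B\otimes B)^\circ\,ds\Big)_{0\le j<A},\ m\int_0^1B\,ds\bigg)=c. \tag{3.2}$$

**Proof.** There is a nondecreasing Lipschitz function $\alpha_0$ on $[0,1]$ with $\alpha_0(0)=0$, $\alpha_0=5\pi/2$ on $[7/8,1]$, and
$$\int_0^1e^{\mathrm i\alpha_0}=\int_0^1e^{2\mathrm i\alpha_0}=0. \tag{3.3}$$
To obtain it, let $\varpi(\alpha)=\frac1{2\pi}(\frac78-\frac14\sin\alpha+\frac14\cos2\alpha)$ on $[\pi/2,2\pi]$, and let $\varpi$ be half of this expression on the rest of $[0,5\pi/2]$. On $[0,7/8]$, take $\alpha_0$ to be the inverse of $\alpha\mapsto\int_0^\alpha\varpi$.

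Consider smooth functions $g(s,r)$ which are $3$-periodic in $r$ and vanish unless the fractional part of $r$ lies in $(0,7/8)$. On $J_i\cup J_i'$, let $B$ be the normalization of
$$\cos\alpha\ \nu_{i-1}+\sin\alpha\ \nu_i,\qquad\alpha=\alpha_0(Ns-i+1)+g(s,Ns).$$
This satisfies (1). Let $\mathcal M_N(g)$ be the left side of (3.2).

For $\mathbf n=\mathbf e$ we have $\nu_i=e_{i+2}$. Thus $B$ is a fixed continuous function of $(s,r)\in[0,1]\times\mathbb R/3\mathbb Z$, evaluated at $r=Ns$. As $N\to\infty$, the map $\mathcal M_N$ converges in $C^1_{\rm loc}$, on any finite-dimensional space of functions $g$, to the map $\mathcal M_\infty$ obtained by averaging in $r$.

For $g=0$, (3.3) shows that the averages of $B$ and $B\otimes B$ over $i-1\le r\le i$ are $0$ and $\frac12(I-e_i\otimes e_i)$. Hence $\mathcal M_\infty(0)=0$.

The derivative $d\mathcal M_\infty(0)$ is onto. Indeed, suppose that $((P_j)_j,\xi)\in\mathbb V$ is orthogonal to its range, and let $P(s)=\sum_js^jP_j$. Since $g$ is arbitrary and $\alpha_0$ sweeps out a whole circle, the function $B\mapsto B\cdot P(s)B+m\,\xi\cdot B$ is constant on each of the three coordinate great circles, for every $s$. Its odd part gives $\xi=0$. Its even part shows that $P(s)$ is a multiple of $I$, so $P(s)=0$.

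Choose a space of functions $g$ which $d\mathcal M_\infty(0)$ maps isomorphically onto $\mathbb V$. By the inverse function theorem and the $C^1$ convergence, for large $N$ the map $\mathcal M_N$ has a smooth right inverse $c\mapsto g_c$ near $c=0$. Take $g=g_c$. ∎

## 4. Reduction to a stress of rank one

### 4.1. Conventions

From now on we assume the hypotheses of Proposition 2.2 and work in the units $(\ell,V)$. Thus $\|E\|_\infty\le\eta^3$, and the time interval has length between $1$ and $\ell^{-2}$. Fix an integer $A\ge11/\epsilon^2$, so that $\kappa^A\le\ell^{11}$. Fix the objects of Section 3 for this $A$ and for $\gamma=1-\epsilon$.

Let $\|f\|_n$ be the spatial $C^{n,1/2}$ norm, taken uniformly in time. We use the following notation.

- $a\lesssim a'$ means $a\le C|\log\ell|^Ca'$, with $C$ depending only on $\epsilon$ and on the number of derivatives involved.
- $f=O(a)$ means $\|f\|_n\lesssim a$ for each $n$.
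- $f\in\mathcal S(a)$ means $f=O(a)$ and $\nabla f=O(\eta)$.
- $f\equiv g$ means $f-g=O(\ell^{10})$.

The numbers of operations and derivatives used below are bounded in terms of $\epsilon$. For $\ell\le\ell_*(\epsilon)$, any fixed positive power of $\kappa$ therefore absorbs all implicit factors.

Logarithms enter through $\mathcal T=\nabla^2\Delta^{-1}$, which satisfies $\|\mathcal Tf\|_n\lesssim\|f\|_n$ on $\ell^{-1}\mathbb T^3$. The Schauder estimate for the seminorm is scale invariant, and the part of the kernel in $|x|\ge1$ has $L^1$ norm at most $C|\log\ell|$.

### 4.2. Mollification

Let $\rho\ge0$ be a radial mollifier supported in the unit ball.

**Lemma 4.1.** *There is a relaxed flow $(\bar u,\bar p,\bar R,\bar k,\bar\varphi)$ with $\bar u=\rho*u$, dissipation $\bar E=\rho*E$, and $(\nabla\bar u,\nabla\bar p,\bar R,\bar k,\bar\varphi)\in\mathcal S(\kappa)$.*

**Proof.** Write $\delta f=f(x-\xi)-(\rho*f)(x)$, and let $\mathbb E$ denote integration against $\rho(\xi)\,d\xi$. Mollifying the momentum equation and (2.2) gives a relaxed flow with $\bar p=\rho*p$ and
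$$\bar R=\rho*R+\mathbb E(\delta u\otimes\delta u),\qquad\bar k=\rho*k+\tfrac12\mathbb E|\delta u|^2,$$
$$\bar\varphi=\rho*\varphi+\mathbb E\big[(\tfrac12|\delta u|^2+\delta k+\delta p)\,\delta u+\delta R\,\delta u\big].$$
By (2.3), all five quantities in the statement are bounded by $C\kappa$.

To estimate their derivatives at $x_0$, subtract $u(x_0)$ from $u$ and $p(x_0)$ from $p$, which changes none of them. On the ball of radius $2$ about $x_0$, the data then differ uniformly by at most $C\eta$ from bounded data with $u,p$ affine and $R,k,\varphi$ constant. For such data the five quantities are constant. After expanding the formulas, every derivative falls on $\rho$. Each derivative of positive order at $x_0$ is therefore bounded by $C\eta$. ∎

### 4.3. Relative variables

Divide the time interval into equal pieces of length $\tau\in[\kappa/2,\kappa]$. For the rest of this section we fix one piece and call it $[0,\tau]$.

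Let $(U,P)$ be the Euler solution with $U(0)=\bar u(0)$, where $P$ has the same mean as $\bar p$. Let $X$ be its flow, and write $f^\#=f\circ X$. For any quintuple with $\operatorname{div}u=0$, define
$$z=u-U,\quad\Pi=p-P,\quad K=k+\tfrac12|z|^2,\quad F=R+z\otimes z,\quad\Psi=\varphi+(K+\Pi)z+Rz. \tag{4.1}$$
Then (2.1) is equivalent to the *linear* system
$$D_Uz+(\nabla U)z+\nabla\Pi+\operatorname{div}F=0,\qquad D_UK+F:\nabla U+\operatorname{div}\Psi=-E. \tag{4.2}$$
More precisely, the left sides of the two momentum equations coincide. The left side of the second equation in (4.2) is that of (2.1), plus the scalar product of $z$ with the left side of the momentum equation.

Let $z[F]$, $\Pi[F]$ and $K[F,\Psi]$ solve (4.2) with $E=0$, $\operatorname{div}z=0$, zero initial data and zero-mean $\Pi$. Define the $\mathbb V$-valued function of the particle label
$$\mu(F,\Psi)=\bigg(\Big(\int_0^1s^j(F^\circ)^\#(\tau s)\,ds\Big)_{0\le j<A},\ \int_0^1\big((\nabla X)^{-1}\Psi^\#\big)(\tau s)\,ds\bigg).$$
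The following lemma is proved in the appendix.

**Lemma 4.2 (Linear estimates).** *The solution $U$ is smooth on $[0,\tau]$, and $\nabla U,\ \nabla X-I\in\mathcal S(\kappa)$. The field $z[F]$ has zero mean, and*
$$\|z[F]\|_n\lesssim\kappa\|\nabla F\|_n,\qquad\|\nabla\Pi[F]\|_n\lesssim\|\nabla F\|_n,\qquad\|\Pi[F]\|_n\lesssim\|F\|_n, \tag{4.3}$$
$$\|z[F](\tau)\|_n+\|K[F,\Psi](\tau)\|_n\lesssim\|\mu(F,\Psi)\|_{n+1}+\kappa^A\|F\|_{n+1}. \tag{4.4}$$

Let $\bar z,\bar\Pi,\bar K,\bar F,\bar\Psi$ be the variables (4.1) of the mollified flow. By uniqueness, $\bar z=z[\bar F]$ and $\bar\Pi=\Pi[\bar F]$. Since $\nabla\bar z=O(\kappa)$, (4.3) gives $\|\bar z\|_n\lesssim\kappa\eta+\kappa^2\|\bar z\|_n$. Consequently
$$\bar z=O(\eta),\qquad\bar\Pi,\bar K,\bar F,\bar\Psi\in\mathcal S(\kappa). \tag{4.5}$$

### 4.4. The rank-one flow

The *phases* of a velocity field $v$ are the functions $\theta_0,\dots,\theta_{N+1}$ defined by
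$$D_v\theta_i=0,\qquad\theta_i|_{t=0}=x_i\quad(i<N),\qquad\theta_i|_{t=\tau}=x_i\quad(i=N,N+1). \tag{4.6}$$
Each $\theta_i-x_i$ is periodic. We write $\nabla\theta$ for the list of their gradients.

**Proposition 4.3 (Rank-one flow).** *There are a divergence-free, zero-mean field $\tilde u$ with phases $\theta_i$, scalars $\tilde p,\tilde k$, and a time-independent $\mathbb V$-valued function $c$ with the following properties. Set $\tilde D=D_{\tilde u}$ and*
$$b=(1+2\tilde k)^{1/2}\,B(t/\tau,\ c\circ X^{-1},\ \nabla\theta). \tag{4.7}$$
*Then $\tilde u,\tilde k,b$ and their spatial derivatives are Lipschitz in time, and $(\tilde u,\tilde k)=(\bar u,\bar k)$ at $t=0$ and $t=\tau$. Moreover*
$$\tilde u-\bar u=O(\eta),\qquad\nabla\tilde u,\ \nabla\tilde p,\ \nabla\theta-\mathbf e\in\mathcal S(\kappa),\qquad b\in\mathcal S(1),\qquad\tilde Db=O(\kappa^{-1}), \tag{4.8}$$
$$\tilde D\tilde u+\nabla\tilde p+\operatorname{div}(b\otimes b)\equiv0, \tag{4.9}$$
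$$\tfrac12\tilde D|b|^2+b\otimes b:\nabla\tilde u+\operatorname{div}(m|b|^2b)\equiv-\bar E. \tag{4.10}$$

**Proof.** *Step 1: A fixed-point map.* Call $Y=(z,K,c)$ admissible if $z=O(\eta)$ is divergence-free with zero mean, $K,c\in\mathcal S(\kappa)$, and $c$ is independent of time. Given $Y$, let $\theta_i$ be the phases of $U+z$, and define $b$ by (4.7) with $K-\frac12|z|^2$ in place of $\tilde k$. Set
$$F=b\otimes b+z\otimes z,\qquad\Pi=\Pi[F],\qquad\Psi=m|b|^2b+(K+\Pi)z+(b\cdot z)b.$$
Since $\nabla(U+z)\in\mathcal S(\kappa)$, differentiating (4.6) gives $\nabla\theta-\mathbf e\in\mathcal S(\kappa)$. By (4.3), it follows that $b,F,\Pi,\Psi\in\mathcal S(1)$. Define $Y^+=(z^+,K^+,c^+)$ by
$$z^+=\bar z+z[F-\bar F],\qquad K^+=\bar K+K[F-\bar F,\Psi-\bar\Psi],\qquad c^+=c-\mu(F-\bar F,\Psi-\bar\Psi).$$
Then $(z^+,\Pi,K^+,F,\Psi)$ solves (4.2) with dissipation $\bar E$. By (4.3) and (4.5), $z^+=O(\eta)$. Integration along $X$ gives $K^+\in\mathcal S(\kappa)$.

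The integrands in $\mu(F,\Psi)$ are affine in $\Pi^\#$, and they are smooth functions of $c$ and of
$$\omega=\big(z^\#,\ K^\#,\ (\nabla\theta)^\#-\mathbf e,\ \nabla X-I\big)\in\mathcal S(\kappa).$$
At $\omega=0$ they are the integrands in (3.2). Hence $\mu(F,\Psi)=c+\mathcal N(Y)$, where $\mathcal N(Y)$ is a time average of $\omega$ multiplied by a smooth function of $(c,\omega,\Pi^\#)$ that is affine in $\Pi^\#$. Therefore
$$c^+=\mu(\bar F,\bar\Psi)-\mathcal N(Y)\in\mathcal S(\kappa), \tag{4.11}$$
and $Y^+$ is admissible.

*Step 2: Contraction with loss of derivatives.* Let $\delta$ denote the difference of quantities associated with two admissible triples. The function $\delta\theta_i$ solves a transport equation with zero data and source $-\delta z\cdot\nabla\theta_i$. Thus $\|\delta\nabla\theta\|_n\lesssim\|\delta z\|_{n+1}$, and
$$\|\delta(F,\Pi,\Psi)\|_n\lesssim\|\delta Y\|_{n+1}. \tag{4.12}$$
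By (4.3), integration along $X$ over a time $\tau\le\kappa$, and (4.11),
$$\|\delta(z^+,K^+)\|_n\lesssim\kappa\|\delta Y\|_{n+2},\qquad\|\delta c^+\|_n\lesssim\|\delta(z,K)\|_{n+2}+\kappa\|\delta c\|_{n+2}.$$
The distance $d_n=\|\delta(z,K)\|_n+\kappa^{1/2}\|\delta c\|_n$ therefore satisfies $d_n^+\lesssim\kappa^{1/2}d_{n+2}$.

Start from $Y=0$ and iterate $2A+1$ times. We obtain an admissible $Y$ with $Y^+-Y=O(\kappa^A)$.

*Step 3: Matching at the final time.* For this $Y$ we have $\mu(F-\bar F,\Psi-\bar\Psi)=c-c^+=O(\kappa^A)$. By (4.4), the value $\mathfrak r$ of $(z^+-\bar z,\ K^+-\bar K)$ at $t=\tau$ is $O(\kappa^A)$. Set
$$(\tilde z,\tilde K)=(z^+,K^+)-\frac t\tau\,\mathfrak r,\qquad\tilde Y=(\tilde z,\tilde K,c).$$
Let $\theta_i,b,\tilde F,\tilde\Pi,\tilde\Psi$ be associated with $\tilde Y$, and put
$$\tilde u=U+\tilde z,\qquad\tilde p=P+\tilde\Pi=\bar p+\tilde\Pi-\bar\Pi,\qquad\tilde k=\tilde K-\tfrac12|\tilde z|^2.$$
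The values of $(\tilde u,\tilde k)$ at $t=0,\tau$ are as required.

We have $\tilde Y-Y=O(\kappa^A)$ and $\tau^{-1}+\|U\|_n\lesssim\ell^{-1}$. By (4.12), $(\tilde z,\tilde\Pi,\tilde K,\tilde F,\tilde\Psi)$ solves (4.2), with dissipation $\bar E$, up to errors $O(\ell^{-1}\kappa^A)$. Undoing (4.1) gives (4.9) and (4.10).

It remains to bound $\tilde Db$. By (4.10), $\tilde D\tilde k=O(1)$. Also $\tilde D\nabla\theta_i=-(\nabla\tilde u)^T\nabla\theta_i$ and $\tilde D(c\circ X^{-1})=\tilde z\cdot\nabla(c\circ X^{-1})$ are $O(1)$. The explicit time dependence in (4.7) contributes $O(\kappa^{-1})$. ∎

## 5. New velocity increment and error estimates

We apply Proposition 4.3 on every piece of the time partition. The resulting $\tilde u$ and $\tilde k$ are Lipschitz on the whole time interval.

### 5.1. Two-scale fields

Choose $M\in[\eta^{-2},2\eta^{-2}]$ with $M/\ell\in\mathbb N$. For $t/\tau\in J_i\cup J_i'$ and a function $\mathsf g(x,t,y)$ with $y\in\mathbb T^2$, define
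$$\mathsf g^\flat(x,t)=\mathsf g(x,t,M\theta_i,M\theta_{i+1}).$$
This is periodic in $x$. Introduce the operators
$$\partial=\nabla\theta_i\,\partial_{y_1}+\nabla\theta_{i+1}\,\partial_{y_2},\qquad\boldsymbol\nabla=\nabla_x+M\partial,\qquad\operatorname{Div}=\boldsymbol\nabla\cdot{}.$$
The components of $\boldsymbol\nabla$ commute with each other, and
$$\nabla(\mathsf g^\flat)=(\boldsymbol\nabla\mathsf g)^\flat,\qquad\tilde D(\mathsf g^\flat)=(\tilde D\mathsf g)^\flat,\qquad\langle\boldsymbol\nabla\mathsf g\rangle=\nabla\langle\mathsf g\rangle.$$
For $\mathsf g$ Lipschitz in $y$ these identities hold almost everywhere, since $(\theta_i,\theta_{i+1})$ is a submersion.

Write $\mathsf g=O_j(a)$ if $\mathsf g$ and each of its $x$-derivatives is $\lesssim a$ in $C^{j,\gamma}(\mathbb T^2_y)$, uniformly in $(x,t)$. This implies $\|\mathsf g^\flat\|_*\lesssim a$. For two-scale fields, $\equiv$ means equality up to $O_0(\ell^{10})$.

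The operator $L=\partial\cdot\partial$ has constant coefficients in $y$ and is close to $\Delta_y$. By Schauder estimates, $L^{-1}$ maps zero-average fields of class $O_j(a)$ to fields of class $O_{j+2}(a)$.

**Lemma 5.1 (Inverse divergence).** *Let $\mathsf g=O_0(\eta)$ be a scalar or vector field with $\langle\mathsf g\rangle=0$. There is a vector field or, respectively, a symmetric tensor field $\mathsf G=O_1(\eta^3)$ with $\langle\mathsf G\rangle=0$ and $\operatorname{Div}\mathsf G\equiv\mathsf g$.*

**Proof.** Let $\mathsf q=L^{-1}\mathsf g$. Set $\mathcal I\mathsf g=\partial\mathsf q$ for scalars, and $\mathcal I\mathsf g=\partial\mathsf q+(\partial\mathsf q)^T-(\partial\cdot\mathsf q)I$ for vectors. Then $\partial\cdot\mathcal I\mathsf g=\mathsf g$. With $\mathcal J=-M^{-1}\operatorname{div}_x\mathcal I$, we have $\operatorname{Div}(M^{-1}\mathcal I)=1-\mathcal J$. Take $\mathsf G=M^{-1}\mathcal I\sum_{0\le j<J}\mathcal J^j\mathsf g$ with $J\ge5/\epsilon$. The error $\mathcal J^J\mathsf g$ is $O_0(\eta^{2J})$. ∎

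### 5.2. Velocity increment

For $t/\tau\in J_i$, put $\mathsf H=h(y_1)$ and $\varsigma=0$. For $t/\tau\in J_i'$, let $s(t)$ increase affinely from $0$ to $1$, and put $\mathsf H=H(s(t),y)$. In that case let $\varsigma$ be the vector in the span of $\nabla\theta_i,\nabla\theta_{i+1}$ with
$$(\varsigma\cdot\nabla\theta_i,\ \varsigma\cdot\nabla\theta_{i+1})=\dot s\,\sigma(s(t),y).$$
Let $\chi=L^{-1}\mathsf H$. By Lemmas 3.1 and 3.2, in both cases
$$\partial\cdot\varsigma=\partial_t\mathsf H,\qquad\varsigma\cdot\partial\mathsf H=0,\qquad b\cdot\partial\ \text{ annihilates }\mathsf H,\ \chi\text{ and }\varsigma. \tag{5.1}$$

Define
$$\mathsf w=M^{-1}\boldsymbol\nabla\times(b\times\partial\chi)=b\mathsf H+\mathsf w_c,\qquad\mathsf w_c=M^{-1}\nabla_x\times(b\times\partial\chi),$$
and set
$$w=\mathsf w^\flat,\qquad u'=\tilde u+w,\qquad p'=\tilde p.$$
Then $\operatorname{Div}\mathsf w=0$ and $\langle\mathsf w\rangle=0$. Since $w$ is a curl, $u'$ is divergence-free with zero mean.

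The field $b\times\partial\chi$ depends on $x$ only through $b$ and $\nabla\theta$, whose gradients are $O(\eta)$. Hence, by (4.8),
$$\mathsf w_c=O_1(\eta^3),\qquad\tilde D\mathsf w_c=O_0(\kappa^{-1}\eta^2),\qquad\boldsymbol\nabla\mathsf w=M\,b\otimes\partial\mathsf H+O_0(\eta). \tag{5.2}$$

We check continuity in time. Where $J_i$ meets $J_i'$, both definitions use the profile $h(M\theta_i)$. Where $J_i'$ meets $J_{i+1}$, both use $h(M\theta_{i+1})$. At a common endpoint of two pieces of the partition, (4.6), Lemma 3.2(1) and Proposition 4.3 show that both sides have the profile $h(Mx_1)$ and $b=(1+2\bar k)^{1/2}e_2$.

In each case $\mathsf w$ is the same function of $x$ and of the one active phase on both sides. Therefore $w$ and $\langle|\mathsf w|^2\rangle$ are Lipschitz in $(x,t)$.

### 5.3. Stress error

Define
$$R_0=b\otimes b-\langle\mathsf w\otimes\mathsf w\rangle,\qquad\mathsf f=\tilde D\mathsf w+(\nabla\tilde u)\mathsf w+\operatorname{Div}\big(\mathsf w\otimes\mathsf w-\langle\mathsf w\otimes\mathsf w\rangle\big).$$
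Then $\langle\mathsf f\rangle=0$, and $R_0=O(\eta^3)$ because $\langle\mathsf H^2\rangle=1$. By (4.9),
$$D_{u'}u'+\nabla p'\equiv\mathsf f^\flat-\operatorname{div}R_0. \tag{5.3}$$

Let $a=\tilde Db+(\nabla\tilde u)b=O(\kappa^{-1})$. By (5.1), $\partial\cdot(b\otimes b\,\mathsf H^2)=0$. Together with $\nabla b=O(\eta)$, (5.2) and $\eta\le\kappa$, this gives
$$\mathsf f=a\mathsf H+b\,\partial_t\mathsf H+O_0(\eta).$$
We invert the divergence on the two main terms explicitly. Set
$$\mathsf S=a\otimes\partial\chi+\partial\chi\otimes a-(a\cdot\partial\chi)I+b\otimes\varsigma+\varsigma\otimes b. \tag{5.4}$$
This tensor is symmetric, odd in $y$, and of class $O_0(\kappa^{-1})$. By (5.1), $\partial\cdot\mathsf S=a\mathsf H+b\,\partial_t\mathsf H$.

Hence $\mathsf f-M^{-1}\operatorname{Div}\mathsf S$ is $O_0(\eta)$ and has zero average. Let $\mathsf S_1=O_1(\eta^3)$ be the tensor which Lemma 5.1 assigns to it, and put
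$$\mathsf R=R_0-M^{-1}\mathsf S-\mathsf S_1.$$
Then
$$\operatorname{Div}\mathsf R\equiv\operatorname{div}R_0-\mathsf f,\qquad\langle\mathsf R\rangle=R_0,\qquad\mathsf R=-M^{-1}\mathsf S+O_0(\eta^3). \tag{5.5}$$

### 5.4. Current error

The work of the new stress is $\mathsf R^\flat:\nabla u'=\mathsf P^\flat$, where $\mathsf P=\mathsf R:(\nabla\tilde u+\boldsymbol\nabla\mathsf w)$. The next lemma contains the cancellation described in Section 1.2.

**Lemma 5.2 (Work of the stress).** *We have $\mathsf P=O_0(\eta)$. Moreover*
$$\tilde Dk_0+\langle\mathsf P\rangle+\operatorname{div}\varphi_0\equiv-\bar E, \tag{5.6}$$
*where*
$$k_0=\tfrac12\big(|b|^2-\langle|\mathsf w|^2\rangle\big),\qquad\varphi_0=m|b|^2b-\big\langle\tfrac12|\mathsf w|^2\mathsf w+\mathsf R\mathsf w\big\rangle,$$
*and both $k_0$ and $\varphi_0$ are $O(\eta^3)$.*

**Proof.** By (5.2) and (5.5), $\mathsf P=-\mathsf S:(b\otimes\partial\mathsf H)+O_0(\eta)$. By (5.1) and (5.4),
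$$\mathsf S:(b\otimes\partial\mathsf H)=(a\cdot b)\,\partial\chi\cdot\partial\mathsf H+|b|^2\,\varsigma\cdot\partial\mathsf H=(a\cdot b)\,\partial\chi\cdot\partial\mathsf H.$$
The energy balance (4.10) gives
$$a\cdot b=\tfrac12\tilde D|b|^2+b\otimes b:\nabla\tilde u\equiv-\bar E-\operatorname{div}(m|b|^2b)=O(\eta).$$
This proves the first assertion.

For the average, use (5.5), $\langle\mathsf w\rangle=0$ and $\operatorname{Div}\mathsf w=0$:
$$\begin{aligned}
\langle\mathsf P\rangle&=R_0:\nabla\tilde u+\operatorname{div}\langle\mathsf R\mathsf w\rangle-\langle\mathsf w\cdot\operatorname{Div}\mathsf R\rangle\\
&\equiv R_0:\nabla\tilde u+\operatorname{div}\langle\mathsf R\mathsf w\rangle+\langle\mathsf w\cdot\mathsf f\rangle\\
&=b\otimes b:\nabla\tilde u+\tfrac12\tilde D\langle|\mathsf w|^2\rangle+\operatorname{div}\big\langle\tfrac12|\mathsf w|^2\mathsf w+\mathsf R\mathsf w\big\rangle.
\end{aligned}$$
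Comparing with (4.10) gives (5.6).

Finally, $k_0=\frac12\operatorname{tr}R_0=O(\eta^3)$. By (5.2) and (5.5),
$$\varphi_0=\big(m-\tfrac12\langle\mathsf H^3\rangle\big)|b|^2b+M^{-1}\langle\mathsf S\mathsf H\rangle b+O(\eta^3).$$
The first term vanishes by Lemma 3.1(2). The second vanishes because $\mathsf S$ is odd and $\mathsf H$ is even. ∎

### 5.5. Proof of Proposition 2.2

By Lemmas 5.1 and 5.2, there is $\mathsf G=O_1(\eta^3)$ with $\operatorname{Div}\mathsf G\equiv\mathsf P-\langle\mathsf P\rangle$. Set
$$\varphi_1=\varphi_0-k_0w-\mathsf G^\flat+\nabla\Delta^{-1}(\bar E-E).$$
Since $\rho$ is radial, Newton's theorem shows that the last term is the convolution of $E$ with a fixed kernel supported in the unit ball. This kernel differs from the gradient of a Newtonian potential by a smooth function. The last term therefore has $C^\gamma$ norm at most $C\eta^3$, and so $\|\varphi_1\|_*\lesssim\eta^3$.

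By (5.3), (5.5) and (5.6), on the whole time interval
$$D_{u'}u'+\nabla p'+\operatorname{div}\mathsf R^\flat=f_*,\qquad D_{u'}k_0+\mathsf R^\flat:\nabla u'+\operatorname{div}\varphi_1=-E+g_*,$$
with $\|f_*\|_\infty+\|g_*\|_\infty\lesssim\ell^{10}$. No terms arise at the junction times, since $u'$ and $k_0$ are Lipschitz. The field $f_*$ has zero mean because $u'$ does.

We now remove these two residuals. Let $j=\Delta^{-1}f_*$ and $R_*=\nabla j+(\nabla j)^T-(\operatorname{div}j)I$, so that $\operatorname{div}R_*=f_*$. By scaling, $\nabla\Delta^{-1}$ maps $L^\infty$ to $C^\gamma$ on $\ell^{-1}\mathbb T^3$ with norm at most $C\ell^{-1}$. Thus $\|R_*\|_*\lesssim\ell^9$, and $g=g_*-R_*:\nabla u'$ satisfies $\|g\|_\infty\lesssim\ell^8$. Let $g_0(t)$ be the spatial mean of $g$, and define
$$R'=\mathsf R^\flat-R_*,\qquad k'=k_0-\int_0^tg_0,\qquad\varphi'=\varphi_1-\nabla\Delta^{-1}(g-g_0).$$
Then $(u',p',R',k',\varphi')$ is a relaxed flow with dissipation exactly $E$.

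The time interval has length at most $\ell^{-2}$, so the corrections to $k_0$ and $\varphi_1$ are $\lesssim\ell^6$. Collecting the estimates, we have
$$\|u'-u\|_\infty+\|\nabla p'\|_*\lesssim1,\qquad\|\nabla u'\|_*\lesssim\eta^{-2},\qquad\|R'\|_*\lesssim\kappa^{-1}\eta^2,\qquad\|(k',\varphi')\|_*\lesssim\eta^3.$$
These imply (2.4) for $\ell\le\ell_*(\epsilon)$.

Apart from the forward integral in $k'$, the construction on each piece of the partition uses only the data on that piece. This gives the last assertion of the proposition. ∎

## Appendix. The linearized Euler equations

**Proof of Lemma 4.2.** Write $D=D_U$.

*Step 1: The background flow.* A smooth Euler solution satisfies
$$D\nabla U=-(\nabla U)^2+\mathcal T\operatorname{tr}\big((\nabla U)^2\big). \tag{A.1}$$
Initially $\nabla U\in\mathcal S(\kappa)$, and $\tau\le\kappa$. The usual transport estimates in $C^{n,1/2}$ and a continuity argument give $\nabla U=O(\kappa)$. In particular the classical solution exists on $[0,\tau]$.

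Differentiating (A.1) gives a homogeneous linear equation for $\nabla^2U$, so $\nabla^2U=O(\eta)$. The bounds for $\nabla X$ follow from $\partial_t\nabla X=(\nabla U)^\#\nabla X$. Composition with $X$ or $X^{-1}$ therefore preserves the classes $O(a)$ and $\mathcal S(a)$.

*Step 2: Proof of (4.3).* Let the antisymmetric matrix $\zeta$ solve
$$D\zeta_{ij}=\mathcal T_{ik}\Gamma_{jk}-\mathcal T_{jk}\Gamma_{ik},\qquad\Gamma=F+(\nabla U)\zeta-\zeta(\nabla U)^T,\qquad\zeta(0)=0. \tag{A.2}$$
In Lagrangian coordinates this is a linear ordinary differential equation in $C^{n,1/2}$, and $\|\zeta\|_n\lesssim\kappa\|F\|_n$. The field $z=\operatorname{div}\zeta$ is divergence-free with zero mean. Using $\operatorname{div}U=0$ and the antisymmetry of $\zeta$, we find
$$Dz+(\nabla U)z+\operatorname{div}F=\operatorname{div}(D\zeta+\Gamma)=\nabla(\mathcal T_{jk}\Gamma_{jk}).$$
So $z$ and $\Pi=-\mathcal T_{jk}\Gamma_{jk}$ solve the first equation of (4.2), and they are unique by the $L^2$ energy estimate. This gives the bound for $\Pi$.

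Taking the divergence of that equation yields $\nabla\Pi=-\mathcal T\big(2(\nabla U)z+\operatorname{div}F\big)$. Grönwall's inequality then gives the other two bounds in (4.3).

*Step 3: Smoothness along trajectories.* This step is a version of the smoothness of Euler particle paths [Ch]. Let $\mathfrak F$ be the smallest algebra of functions which contains $1$ and the entries of $\nabla U$ and is invariant under all $\mathcal T_{ij}$. Let $\mathfrak A$ be the algebra of operators generated by the $\mathcal T_{ij}$ and by multiplication by elements of $\mathfrak F$. Each fixed expression in $\mathfrak F$ is $O(1)$, and each fixed expression in $\mathfrak A$ has norm $\lesssim1$ on $C^{n,1/2}$. We claim that
$$D\mathfrak F\subset\mathfrak F,\qquad[D,\mathfrak A]\subset\mathfrak A. \tag{A.3}$$

For a matrix field $Z$, set $(\mathcal QZ)_{ij}=\mathcal T_{jk}(Z_{ik}-Z_{ki})+\mathcal T_{ij}\operatorname{tr}Z$. Then $\mathcal Q\nabla v=\nabla v$ for every periodic vector field $v$. For a scalar $f$, apply this to
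$$\nabla\big(D\nabla\Delta^{-1}f\big)=D\mathcal Tf+(\mathcal Tf)\nabla U.$$
The matrix $D\mathcal Tf$ is symmetric, and its trace differs from $Df$ by a function of time. Hence $\mathcal QD\mathcal Tf=\mathcal TDf$, and
$$[D,\mathcal T]f=(\mathcal Q-1)\big((\mathcal Tf)\nabla U\big).$$
Thus $[D,\mathcal T_{ij}]\in\mathfrak A$. Together with (A.1) and the Leibniz rule, this proves (A.3) by induction on the length of an expression.

*Step 4: Proof of (4.4).* The isotropic part of $F$ drops out of (A.2). So
$$\partial_t\zeta^\#=\mathcal A(t)\zeta^\#+\mathcal B(t)(F^\circ)^\#,$$
where $\mathcal A$ and $\mathcal B$ are matrices of operators in $\mathfrak A$, conjugated by composition with $X$. This conjugation turns $[D,\cdot\,]$ into $\partial_t$. By (A.3), all time derivatives of $\mathcal A$ and $\mathcal B$ have norm $\lesssim1$.

Let $\mathcal E(t)$ be the propagator from time $t$ to time $\tau$, so that $\partial_t\mathcal E=-\mathcal E\mathcal A$. All time derivatives of $\mathcal E\mathcal B$ then have norm $\lesssim1$. By Duhamel's formula and the Piola identity,
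$$\zeta^\#(\tau)=\int_0^\tau\mathcal E\mathcal B\,(F^\circ)^\#\,dt,\qquad K^\#(\tau)=-\int_0^\tau(\nabla U)^\#:(F^\circ)^\#\,dt-\operatorname{div}\int_0^\tau(\nabla X)^{-1}\Psi^\#\,dt.$$
Replace $\mathcal E\mathcal B$ and $(\nabla U)^\#$ by their Taylor polynomials of degree $A-1$ at $t=0$. The remainders have norm $\lesssim\kappa^A$. Every other term is a bounded operator, or the divergence, applied to a component of $\mu(F,\Psi)$. Since $z=\operatorname{div}\zeta$, this proves (4.4). ∎

## References

[BDIS] T. Buckmaster, C. De Lellis, P. Isett, L. Székelyhidi Jr., *Anomalous dissipation for 1/5-Hölder Euler flows*, Ann. of Math. 182 (2015).

[BDSV] T. Buckmaster, C. De Lellis, L. Székelyhidi Jr., V. Vicol, *Onsager's conjecture for admissible weak solutions*, Comm. Pure Appl. Math. 72 (2019).

[Ch] J.-Y. Chemin, *Régularité de la trajectoire des particules d'un fluide parfait incompressible remplissant l'espace*, J. Math. Pures Appl. 71 (1992).

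[CL] A. Cheskidov, X. Luo, *Sharp nonuniqueness for the Navier–Stokes equations*, Invent. Math. 229 (2022).

[CET] P. Constantin, W. E, E. Titi, *Onsager's conjecture on the energy conservation for solutions of Euler's equation*, Comm. Math. Phys. 165 (1994).

[DK] C. De Lellis, H. Kwon, *On nonuniqueness of Hölder continuous globally dissipative Euler flows*, Anal. PDE 15 (2022).

[DS1] C. De Lellis, L. Székelyhidi Jr., *On admissibility criteria for weak solutions of the Euler equations*, Arch. Ration. Mech. Anal. 195 (2010).

[DS2] C. De Lellis, L. Székelyhidi Jr., *Dissipative continuous Euler flows*, Invent. Math. 193 (2013).

[DDII] L. De Rosa, T. D. Drivas, M. Inversi, P. Isett, *Intermittency and dissipation regularity in turbulence*, arXiv:2502.10032.

[DR] J. Duchon, R. Robert, *Inertial energy dissipation for weak solutions of incompressible Euler and Navier–Stokes equations*, Nonlinearity 13 (2000).

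[EZ] T. Elgindi, A. Zlatoš, *Universal mixers in all dimensions*, Adv. Math. 356 (2019).

[GKN] V. Giri, H. Kwon, M. Novack, *The $L^3$-based strong Onsager theorem*, Ann. of Math. 204 (2026); arXiv:2305.18509.

[GR] V. Giri, R.-O. Radu, *The Onsager conjecture in 2D: a Newton–Nash iteration*, Invent. Math. 238 (2024).

[Is1] P. Isett, *A proof of Onsager's conjecture*, Ann. of Math. 188 (2018).

[Is2] P. Isett, *Nonuniqueness and existence of continuous, globally dissipative Euler flows*, Arch. Ration. Mech. Anal. 244 (2022).

[Is3] P. Isett, *On the endpoint regularity in Onsager's conjecture*, Anal. PDE 17 (2024).

[Kä] A. Källén, *Isometric embedding of a smooth compact manifold with a metric of low regularity*, Ark. Mat. 16 (1978).

[NV] M. Novack, V. Vicol, *An intermittent Onsager theorem*, Invent. Math. 233 (2023).

[YZ] Y. Yao, A. Zlatoš, *Mixing and un-mixing by incompressible flows*, J. Eur. Math. Soc. 19 (2017).
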